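# A Higman embedding theorem for totally disconnected locally compact groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every compactly generated totally disconnected locally compact (t.d.l.c.) group is a closed, undistorted subgroup of a compactly presented one. No computability hypothesis is needed. More generally, the closed subgroups of compactly presented t.d.l.c. groups are exactly the groups acting properly on connected graphs of bounded degree. The overgroup can be taken simple exactly when the action can be taken faithful. This answers questions of Caprace–Cornulier and de la Salle–Tessera. We also show that the embedding theorem fails without total disconnectedness.

## 1. Introduction

Melnikov and Nies [MN] developed a computability theory for t.d.l.c. groups and proposed that all natural such groups have computable presentations. For discrete groups, the basic link between computability and algebra is Higman's theorem [Hi]: a finitely generated group embeds in a finitely presented group if and only if it is recursively presented.

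A locally compact group is *compactly presented* if it has a compact generating set with defining relations of bounded length. We determine the closed subgroups of compactly presented t.d.l.c. groups. Computability plays no part in the answer.

Throughout, an *embedding* is a topological isomorphism onto a closed subgroup. An embedding of compactly generated groups is *undistorted* if it is a quasi-isometric embedding for the word metrics.

**Theorem A.** *For a t.d.l.c. group $G$, the following are equivalent.*

1. *$G$ embeds in a compactly presented t.d.l.c. group.*
2. *$G$ embeds in a compactly generated t.d.l.c. group.*
3. *$G$ acts on a connected graph of bounded degree with compact open vertex stabilizers.*

*Every compactly generated t.d.l.c. group has an undistorted embedding in a compactly presented t.d.l.c. group.*

**Theorem B.** *A t.d.l.c. group $G$ embeds in a compactly presented, abstractly simple t.d.l.c. group if and only if it embeds in $\operatorname{Aut}(X)$ for some connected graph $X$ of bounded degree. If such a $G$ is compactly generated, the embedding in the simple group can be chosen undistorted.*

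**Corollary C.**

1. *Every countable group is a discrete subgroup of a compactly presented simple t.d.l.c. group.*
2. *There are $2^{\aleph_0}$ quasi-isometry classes of large-scale simply connected, locally finite, vertex-transitive graphs, and hence of compactly presented t.d.l.c. groups. Uncountably many of these classes contain simple groups.*
3. *For every oracle, some compactly presented simple t.d.l.c. group does not coarsely embed in any t.d.l.c. group that is computable, in the sense of [MN], relative to that oracle.*

**Theorem D.** *Some compactly generated one-dimensional Lie group does not embed in any compactly presented locally compact group.*

### Previous results

For discrete groups, Olshanskii [Ol] made Higman's embedding undistorted. Leary [Le] removed the recursion hypothesis by weakening finite presentability to type $FP_2$, and Bartholdi–Mikhailov [BM] extended this to $FP_n$. The recent preprints [OA] prove the Boone–Higman conjecture and an $F_\infty$ version of Higman's theorem. Both necessarily have computability hypotheses.

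For non-discrete groups, Caprace and Cornulier [CC] showed that some second countable t.d.l.c. groups embed in no compactly generated group. They obtained compactly generated overgroups for σ-compact abelian groups and for compact-by-countable groups. They asked whether a proper, or a nontrivial, continuous action on a connected graph of bounded degree yields such an action on a vertex-transitive one [CC, Remark 2.3]. Theorem A answers the first question positively. Theorem B, applied to $\operatorname{Aut}(X)$, answers the second.

De la Salle and Tessera constructed continuum many *isometry* classes of large-scale simply connected vertex-transitive graphs. They asked whether there are uncountably many quasi-isometry classes [ST, §1.2], which Corollary C answers. Giersbach [Gi] obtained continuum many quasi-isometry classes of compactly *generated* non-discrete simple groups.

I know of no earlier general embedding theorem into compactly presented groups. Theorem A appears to be new even for finitely generated discrete groups that are not recursively presented.

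### Outline

A stable letter of a t.d.l.c. HNN extension must conjugate one open subgroup onto another, and a given group may have few isomorphic open subgroups. Section 3 shows that two open subgroups with a common discrete quotient (by compact kernels) become isomorphic after a compact extension. It also gives a criterion for a prescribed subgroup to lift to that extension.

Section 4 stores an arbitrary set of relations in one 2-adic integer. Section 5 embeds $G$ in a group acting cocompactly on a simply connected complex with compact-by-discrete stabilizers. Section 6 derives the relations of these stabilizers from relations of bounded length.

Benign subgroups and the rope trick are due to Higman [Hi] (see [LS, IV.7]), and were used beyond the recursive setting by Leary [Le]. The tree construction in Section 3 is in the spirit of the universal groups of Burger–Mozes [BuM] and Smith [Sm]; see also [LLMW].

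## 2. Preliminaries

Homomorphisms of topological groups are continuous. A *cover* is an open surjective homomorphism with compact kernel. If a composite $\pi f$ of homomorphisms is an embedding, then so is $f$. Graphs are simple, and distances in a simplicial complex are measured in its 1-skeleton.

We use the following standard facts [CH, Chapters 2 and 8].

- **(P1)** Compact presentability is preserved by finite products and finite extensions. It passes in both directions along covers.
- **(P2)** An HNN extension of a t.d.l.c. group along isomorphisms between open subgroups is a t.d.l.c. group in which the base group is open. The fundamental group of a finite graph of compactly presented groups, with compactly generated open edge groups, is compactly presented.
- **(P3)** A compactly generated t.d.l.c. group acts vertex-transitively, with compact open stabilizers, on a connected locally finite graph, called a Cayley–Abels graph. The orbit map is a quasi-isometry. The group is compactly presented if and only if the graph is large-scale simply connected.

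Let $B$ be a t.d.l.c. group and $\Sigma\subseteq B$ a compact open symmetric set containing $1$. Define
$$B_\Sigma=\langle\, [s]\ (s\in\Sigma)\mid [s][s']=[ss']\text{ whenever }s,s',ss'\in\Sigma\,\rangle ,$$
and let $\pi\colon B_\Sigma\to B$ send $[s]$ to $s$.

Choose a compact open subgroup $W$ with $W\Sigma W=\Sigma$. For $s\in\Sigma$ and $w\in W\cap s^{-1}Ws$ we have $[s][w][s]^{-1}=[sws^{-1}]$. Hence $B_\Sigma$ has a group topology in which $[W]\cong W$ is open. It is a compactly presented t.d.l.c. group, and $\pi$ is a local homeomorphism. For $\Sigma\subseteq\Sigma'$ there is a natural homomorphism $B_\Sigma\to B_{\Sigma'}$.

Call a closed subgroup $N\le B$ *liftable* if, for some $\Sigma$, there is a homomorphism $\lambda\colon N\to B_\Sigma$ with $\pi\lambda=\mathrm{id}_N$. We keep the name $\lambda$ when $\Sigma$ is enlarged. A liftable subgroup embeds in a compactly presented t.d.l.c. group, and its closed subgroups are liftable.

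**Lemma 2.1.**

*(a) Let $S\subseteq B$ be compact and $k\in\mathbb N$. For all large $\Sigma$, every relation of length at most $k$ among elements $s\in S$ holds among the elements $[s]$.*

*(b) If $\lambda$ is a lift of $N$ and $S\subseteq N$ is compact, then for all large $\Sigma$ we have $\lambda(s)=[s]$ for all $s\in S$.*

*(c) Compactly presented closed subgroups are liftable.*

*Proof.* For (a), take $\Sigma\supseteq(S\cup S^{-1}\cup\{1\})^k$. For (b), the compact set $\lambda(S)$ consists of words of bounded length, so (a) applies. For (c), take a compact presentation whose generating set is an identity neighbourhood in $N$. By (a), $s\mapsto[s]$ extends to a lift. ∎

## 3. The gluing lemma

Let $A$ be a t.d.l.c. group. *Gluing data* consist of a set $J$ and, for each $j\in J$, a discrete group $Q_j$, open subgroups $E_j^\pm\le A$, and covers $q_j^\pm\colon E_j^\pm\to Q_j$.

**Lemma 3.1.** *Given gluing data, there is a cover of t.d.l.c. groups $p\colon\hat A\to A$ with the following properties. Write $\hat E=p^{-1}(E)$ for $E\le A$.*

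*(a) There are topological isomorphisms $\theta_j\colon\hat E_j^+\to\hat E_j^-$ with $q_j^-p\,\theta_j=q_j^+p$.*

*(b) Let $\mathcal F$ be a conjugation-invariant family of closed subgroups of $A$. Suppose that for every $S\in\mathcal F$, every $j$ and each sign, there is a homomorphism*
$$f\colon S\cap E_j^\pm\to E_j^\mp\qquad\text{with}\qquad q_j^\mp f=q_j^\pm$$
*whose image lies in a member of $\mathcal F$. Then $p$ has a continuous homomorphic section over each $S\in\mathcal F$.*

*Proof.* For $\varepsilon=(j,\pm)$, write $E_\varepsilon,q_\varepsilon$ for the corresponding data, $C_\varepsilon=\ker q_\varepsilon$, and $\bar\varepsilon=(j,\mp)$.

**Construction.** We build a tree $T$ whose vertices $v$ carry copies $A_v$ of $A$, regarded as right $A$-sets. A *port* at $v$ is a pair $(\varepsilon,X)$, where $X=xE_\varepsilon\subseteq A_v$. The set $X/C_\varepsilon$ is a free transitive right $Q_j$-set.

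Start with a vertex $v_0$ with $A_{v_0}=A$. Join each unused port $(\varepsilon,X)$ by an edge to a port $(\bar\varepsilon,X')$ at a new vertex, and choose a $Q_j$-equivariant *gluing bijection* $X/C_\varepsilon\to X'/C_{\bar\varepsilon}$. Repeat. In the resulting tree, the edges at each vertex correspond bijectively to its ports.

The bijections of $\bigsqcup_vA_v$ that commute with the right $A$-action form the topological group $A^{V(T)}\rtimes\operatorname{Sym}(V(T))$. Let $\mathbb A$ be the closed subgroup of those that take joined ports to joined ports and commute with the gluing bijections. Let $\hat A$ be the stabilizer of $v_0$ in $\mathbb A$, and define $p$ by $g(x)=p(g)x$ for $x\in A_{v_0}$.

We use the following extension step. Suppose $(\varepsilon,X)$ at $v$ is joined to $(\bar\varepsilon,X')$ at $v'$, and fix $x'\in X'$. Let $g\colon A_v\to A_w$ be an $A$-map, and let $w'$ be the neighbour of $w$ at the port $(\varepsilon,gX)$.

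> $(*)$ An $A$-map $g'\colon A_{v'}\to A_{w'}$ is compatible with $g$ along this edge exactly when $g'(x')$ lies in one particular coset of $C_{\bar\varepsilon}$. This coset is a locally constant function of $g$.

Applying $(*)$ outwards extends any $A$-map $A_v\to A_w$ to an element of $\mathbb A$. Indeed, the induced map of $T$ is locally bijective, hence bijective. So $p$ is surjective.

Let $\Xi\subseteq A$ be compact. By $(*)$, the compactness of the groups $C_\varepsilon$, and induction on the distance from $v_0$, the set $p^{-1}(\Xi)x$ is relatively compact for each $x\in\bigsqcup A_v$. The same holds for $\Xi^{-1}$. By Tychonoff's theorem, the closed set $p^{-1}(\Xi)$ is compact. Thus $p$ is proper, $\hat A$ is t.d.l.c., and $p$ is a cover.

**(a)** Fix $j$ and drop it from the notation. Let $e^\pm$ be the edge at the port $(\pm,E^\pm)$ of $v_0$. Its stabilizer in $\mathbb A$ is $\hat E^\pm$. In the port at the far end of $e^-$, choose $x'$ such that $x'C^+$ is glued to $C^-$. Choose $g\in\mathbb A$ sending $1\in A_{v_0}$ to $x'$.

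Then $ge^+=e^-$, so conjugation by $g$ is an isomorphism $\theta\colon\hat E^+\to\hat E^-$. For $h\in\hat E^+$ we have $\theta(h)x'=x'p(h)$. Since $\theta(h)$ commutes with the gluing bijection of $e^-$, it follows that $q^-p\,\theta(h)=q^+p(h)$.

**(b)** Let $S$ act on $A_{v_0}$ by left multiplication. We extend this action over larger and larger balls of $T$, compatibly with the gluings, while maintaining the following condition. Each vertex stabilizer $S_v$ is open in $S$, and for $x\in A_v$ the map $\alpha_x\colon S_v\to A$ defined by $sx=x\alpha_x(s)$ is a continuous homomorphism with image in a member of $\mathcal F$. Changing $x$ conjugates $\alpha_x$, so the choice of $x$ is irrelevant.

The action on a ball permutes its outward edges. Choose one edge from each orbit, say joining $(\varepsilon,X)$ at $v$ to $(\bar\varepsilon,X')$ at a new vertex $v'$. Choose $x\in X$ and $x'\in X'$ with $xC_\varepsilon$ glued to $x'C_{\bar\varepsilon}$. The stabilizer $S_{v'}=\alpha_x^{-1}(E_\varepsilon)$ is open. Let it act on $A_{v'}$ by the $A$-maps determined by
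$$sx'=x'f(\alpha_x(s)),$$
where $f$ is given by the hypothesis. This action is compatible with the gluing and satisfies our condition.

Choose representatives $s_i$ for $S/S_{v'}$, including $1$. By $(*)$, choose $A$-maps $\gamma_i\colon A_{v'}\to A_{s_iv'}$ compatible with $s_i$, taking the identity for $s_i=1$. If $ss_i=s_ks'$ with $s'\in S_{v'}$, let $s$ act on $A_{s_iv'}$ by $\gamma_ks'\gamma_i^{-1}$. This induced action extends the action to the next ball and preserves the condition.

In the limit we obtain a section $S\to\hat A$. It is continuous because each of its coordinates is. ∎

The *glued group* is the t.d.l.c. HNN extension
$$A^*=\langle\,\hat A,\ t_j\ (j\in J)\mid t_jht_j^{-1}=\theta_j(h)\ \ (h\in\hat E_j^+)\,\rangle .$$
For each subgroup $Q'\le Q_j$, the element $t_j$ conjugates the preimage of $Q'$ in $\hat E_j^+$ onto its preimage in $\hat E_j^-$. If $A$ is σ-compact and $J$ is countable, then $A^*$ is σ-compact.

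**Lemma 3.2.** *Suppose also that $A$ acts on a connected simplicial complex $Z$ with open vertex stabilizers, and let $\delta\ge1$. For each $j$, let $Z_j^\pm$ be a nonempty $E_j^\pm$-invariant set of vertices of diameter at most $\delta$. Let $\beta_j\colon Z_j^+\to Z_j^-$ be a bijection such that*
$$\beta_j(e^+z)=e^-\beta_j(z)\quad\text{whenever } q_j^+(e^+)=q_j^-(e^-).$$
*Then $A^*$ acts with open vertex stabilizers on a connected simplicial complex $Z^*\supseteq Z$ that is the union of the translates of $Z$. The group $\hat A$ acts on $Z$ through $p$, the element $t_j$ acts on $Z_j^+$ as $\beta_j$, and $d_Z\le\delta\, d_{Z^*}$ on $Z$.*

*Proof.* The vertices of $Z^*$ are the pairs $(g,z)$, with $g\in A^*$ and $z$ a vertex of $Z$, modulo the equivalence relation generated by
$$(ga,z)\sim(g,p(a)z)\quad(a\in\hat A),\qquad (gt_j,z)\sim(g,\beta_jz)\quad(z\in Z_j^+).\tag{1}$$
The simplices are the translates of simplices of $Z$.

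The first relation gives one copy of $Z$ for each vertex of the Bass–Serre tree. By the condition on $\beta_j$, the second gives one partial bijection between adjacent copies for each edge. Since these are arranged in a tree, each copy embeds. Moreover, a vertex common to two copies lies in all the gluing sets between them.

Take an edge path with endpoints in $Z$, and assign to each of its edges a copy containing it. A maximal run of edges assigned to one branch of the tree at the base vertex starts and ends in a single gluing set in $Z$. Replace each such run by a path in $Z$ of length at most $\delta$. This proves the inequality. ∎

## 4. Encoding arbitrary relations

Call a discrete group *visible* if it is isomorphic to $O/C$, where $O$ is an open subgroup of a compactly presented t.d.l.c. group and $C$ is a compact open normal subgroup of $O$.

Subgroups and finite direct products of visible groups are visible. By Higman's theorem, so are finitely generated recursively presented groups.

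**Lemma 4.1.** *If $\Gamma_1,\Gamma_2$ are visible and $B$ is a finitely generated common subgroup, then $\Gamma_1*_B\Gamma_2$ is visible.*

*Proof.* Write $\Gamma_1\times\Gamma_2=O/C$ with $O$ open in a compactly presented group $A$. Let $E^+$ and $E^-$ be the preimages of $B\times1$ and $1\times B$. Each covers $B$. The glued group $A^*$ is compactly presented by (P1) and (P2).

By Britton's lemma, the open subgroup $\langle\hat O,t\rangle$ is the HNN extension of $\hat O$ along $\theta$. It normalizes $\hat C$, and its quotient by $\hat C$ is the HNN extension of $\Gamma_1\times\Gamma_2$ that conjugates $B\times1$ to $1\times B$. In this visible group, $t\Gamma_1t^{-1}$ and $\Gamma_2$ generate $\Gamma_1*_B\Gamma_2$. ∎

Let $\Gamma$ be finitely generated and visible. Call a subgroup $B\le\Gamma$ *benign* if the double $\Gamma*_B\Gamma$ is visible.

**Lemma 4.2.**

*(a) If $\Gamma\le\Gamma'$, where $\Gamma'$ is visible, and $B'\le\Gamma'$ is finitely generated, then $\Gamma\cap B'$ is benign.*

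*(b) If $B_1,B_2$ are benign, so is $B=\langle B_1,B_2\rangle$.*

*(c) If $\Gamma$ is finitely presented, every subgroup generated by a computable sequence of words is benign.*

*Proof.* (a) By normal forms, $\Gamma*_{\Gamma\cap B'}\Gamma$ embeds in $\Gamma'*_{B'}\Gamma'$.

(b) Amalgamating the two doubles over $\Gamma$ gives the visible group
$$\Gamma_1*_{B_1}\Gamma*_{B_2}\Gamma_2=(\Gamma_1*_{B_1}B*_{B_2}\Gamma_2)*_B\Gamma,$$
where $\Gamma_1,\Gamma_2$ are copies of $\Gamma$. The bracketed factor is $\langle\Gamma_1,\Gamma_2\rangle$. It is finitely generated and meets $\Gamma$ in $B$, so (a) applies.

(c) The double is recursively presented. ∎

**Proposition 4.3.** *If $F$ is a finitely generated free group and $R$ is any normal subgroup, then $F*_RF$ is visible.*

*Proof.* Fix a computable enumeration $w_1,w_2,\dots$ of $F$, and put
$$\xi=\sum_{n\,:\,w_n\in R}2^{n-1}\in\mathbb Z_2 .$$
Let $V=\mathbb Z[1/2]^2\times\mathbb Q_2$, with $\mathbb Z[1/2]$ discrete. Define automorphisms of $V$ by
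$$x(a,b,c)=(2a,2b,c),\qquad y(a,b,c)=(a,b,2c),\qquad \tau(a,b,c)=(a,b,c+a\xi-b).$$

The group $V\rtimes\langle x,y\rangle$ is the direct product of ascending HNN extensions of $\mathbb Z^2$ and of $\mathbb Z_2$, so it is compactly presented. Its open subgroup $V\rtimes\langle xy\rangle$ is compactly generated. Since $\tau$ commutes with $xy$, it extends to an automorphism of this subgroup fixing $xy$. Let $D$ be the corresponding HNN extension of $V\rtimes\langle x,y\rangle$, with stable letter $t$. It is compactly presented.

Put $u=(1,0,0)$, $v=(0,1,0)$ and $C=\{(0,0)\}\times\mathbb Z_2$. The elements $u,v,x,t$ centralize the compact open subgroup $C$. Hence
$$\Lambda=\langle C,u,v,x,t\rangle/C$$
is visible and finitely generated.

For $j\ge1$, let $n=n(j)$ be defined by $2^{n-1}\le j<2^n$, and let $c_j$ be the word $[t,x^{-n}uv^jx^n]$, where $[g,h]=ghg^{-1}h^{-1}$. Its value in $D$ is $(0,0,2^{-n}(\xi-j))$. So $c_j=1$ in $\Lambda$ exactly when $j\equiv\xi \pmod{2^n}$. For a given $n$, such a $j$ exists exactly when the digit of $2^{n-1}$ in $\xi$ is $1$. Therefore
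$$R=\{\,w_{n(j)} : c_j=1\text{ in }\Lambda\,\}.\tag{2}$$

The free product $\Lambda'=\Lambda*\langle f\rangle*\langle g\rangle$ with two infinite cyclic groups is visible. Put $d_j=g^j[f,c_j]g^{-j}$. If $c_j=1$ in $\Lambda$, then $d_j=1$ in $\Lambda'$. The remaining $d_j$ freely generate a free group, since they have infinite order and the subgroups $g^j(\Lambda*\langle f\rangle)g^{-j}$ generate their free product.

Let $F'$ be free on the letters $u,v,x,t,f,g$, and let $\rho\colon F'\to\Lambda'$ be the natural map. In $\Gamma=F'\times F$ consider
$$B_1=\ker\rho\times1,\qquad B_2=\langle\,(d_j,w_{n(j)}):j\ge1\,\rangle .$$
The graph of $\rho\times\mathrm{id}_F$ is a finitely generated subgroup of $\Gamma\times(\Lambda'\times F)$ that meets $\Gamma$ in $B_1$. So $B_1$ is benign. The words generating $B_2$ form a computable sequence, independent of $\xi$, so $B_2$ is benign. Hence $B_1B_2$ is benign.

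An element $(1,w)$ lies in $B_1B_2$ exactly when $w=U(w_{n(1)},w_{n(2)},\dots)$ for some word $U$ with $U(d_1,d_2,\dots)=1$ in $\Lambda'$. These words $U$ form the normal closure of the variables whose index $j$ satisfies $c_j=1$ in $\Lambda$. By (2),
$$B_1B_2\cap(1\times F)=1\times R.$$
Thus $F*_RF$ embeds in the visible group $\Gamma*_{B_1B_2}\Gamma$. ∎

## 5. From a graph to a cocompact complex

Call an action of a σ-compact t.d.l.c. group $P$ on a simplicial complex $Z$ *tame* if the following hold.

- $Z$ is connected and simply connected, with finitely many orbits of simplices.
- For each vertex $z$ there is a compact open subgroup $K_z$ of $P$ fixing $z$, and $K_{gz}=gK_zg^{-1}$ for all $g\in P$.
- The edges have a $P$-invariant orientation such that $K_{z'}\le K_z$ for each edge $z\to z'$.

The complex need not be locally finite. Each stabilizer $P_z$ is open and has $K_z$ as a normal subgroup.

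**Proposition 5.1.** *Let $G$ act on a connected graph $X$ of degree at most $d$, with compact open vertex stabilizers. Then $G$ embeds in a group $P$ with a tame action on a complex $Z$ such that:*

*(a) for some vertices $x_0,z_0$ and some constant $\delta$, we have $d_X(x_0,gx_0)\le\delta\,d_Z(z_0,gz_0)$ for all $g\in G$;*

*(b) every element of $G$ that acts trivially on $Z$ acts trivially on $X$.*

*Proof.* **Step 1: frames.** A *frame* $y$ is a vertex $\bar y$ of $X$ together with a linear ordering of its neighbours. Let $\Phi$ be the graph of frames, in which distinct frames $y,y'$ are adjacent when $d_X(\bar y,\bar y')\le1$. It is connected. The fibre $\Phi_x$ over a vertex $x$ has at most $d!$ elements. Put
$$M=\prod_{x}\operatorname{Sym}(\Phi_x),\qquad A=M\rtimes G .$$
This is a σ-compact t.d.l.c. group acting on $\Phi$ and on $X$, with $M$ acting trivially on $X$. For a nonempty finite set $Y$ of frames, its pointwise stabilizer $K_Y\le A$ is compact and open.

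Let $\mathcal F$ consist of $M$ and all conjugates of $G$. The purpose of frames is the following property.

> $(\dagger)$ If $S\in\mathcal F$ and $s\in S$ fixes a frame $y$, then $s$ fixes every vertex of $X$ within distance $1$ of $\bar y$.

This is clear for $M$. Otherwise $s=mgm^{-1}$ with $m\in M$ and $g\in G$. Then $g$ fixes the frame $m^{-1}y$ over $\bar y$, and $s$ acts on $X$ as $g$ does.

**Step 2: filling loops.** Define a simplicial complex $Z_0$ whose vertices are the nonempty finite connected subsets $Y$ of $\Phi$. A *triple* $\sigma=(Y,y,y')$ consists of such a set and two frames with $\bar y$ and $\bar y'$ within distance $1$ of $\bar Y$. The simplices of $Z_0$ are the nonempty subsets of the sets
$$\Delta_\sigma=\{Y,\ Y\cup\{y\},\ Y\cup\{y,y'\}\}.$$
The complex $Z_0$ is connected, and $A$ acts on it with open vertex stabilizers. Adjacent vertices project to subsets of $X$ at Hausdorff distance at most $1$, so
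$$d_X(\bar y,\bar y')\le d_{Z_0}(\{y\},\{y'\}).\tag{3}$$

Define an equivariant map $c\colon\Phi\to Z_0$ by sending $y$ to $\{y\}$ and an edge $yy'$ to the path $\{y\},\{y,y'\},\{y'\}$. We claim that $c$ sends every loop to a null-homotopic loop.

Let $y_0,\dots,y_n=y_0$ be a closed path, extended periodically. Put $Y_i^l=\{y_i,\dots,y_{i+l}\}$, and let $\gamma_l$ be the loop
$$Y_0^l,\ Y_0^{l+1},\ Y_1^l,\ Y_1^{l+1},\ \dots,\ Y_n^l .$$
The simplices of the triples $(Y_i^l,y_{i-1},y_{i+l+1})$ and $(Y_i^l,y_{i+l+1},y_{i-1})$ give a homotopy between the paths
$$Y_{i-1}^{l+1},\ Y_i^l,\ Y_i^{l+1}\qquad\text{and}\qquad Y_{i-1}^{l+1},\ Y_{i-1}^{l+2},\ Y_i^{l+1}.$$
So $\gamma_l$ is freely homotopic to $\gamma_{l+1}$. The image of our loop is $\gamma_0$, and $\gamma_n$ is constant. This proves the claim.

**Step 3: finitely many orbits.** For each triple $\sigma=(Y,y,y')$, choose $x,x'\in\bar Y$ within distance $1$ of $\bar y,\bar y'$ respectively. Let $\Omega_\sigma$ be the set of all frames over the closed $1$-balls about $x$ and $x'$. It is $K_Y$-invariant, contains $y$ and $y'$, and has at most $N=2(d+1)\,d!$ elements. Let $Q_\sigma$ be the image of $K_Y$ in $\operatorname{Sym}(\Omega_\sigma)$.

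The *type* of $\sigma$ is the isomorphism class of the set $\Omega_\sigma$ equipped with its partition into fibres, the subset $Y\cap\Omega_\sigma$, the points $y,y'$, and the permutation group $Q_\sigma$. There are finitely many types. Choose a representative of each.

Let $\sigma$ have representative $\sigma_0$, with first entry $Y_0$, and choose an isomorphism $\beta\colon\Omega_\sigma\to\Omega_{\sigma_0}$ of these structures. Define gluing data, indexed by the countably many triples, by
$$E_\sigma^+=K_Y,\quad q_\sigma^+(k)=\beta\,(k|_{\Omega_\sigma})\,\beta^{-1};\qquad E_\sigma^-=K_{Y_0},\quad q_\sigma^-(k)=k|_{\Omega_{\sigma_0}}.$$
Both maps are covers of $Q_{\sigma_0}$.

We check the hypothesis of Lemma 3.1(b). Let $S\in\mathcal F$ and $s\in S\cap K_Y$. By $(\dagger)$, $s$ preserves every fibre in $\Omega_\sigma$. So $q_\sigma^+(s)$ preserves every fibre in $\Omega_{\sigma_0}$, and it fixes $Y_0\cap\Omega_{\sigma_0}$ pointwise. Extending it by the identity gives an element $f(s)\in M\cap K_{Y_0}$. This homomorphism $f$ is as required, and the other sign is symmetric. Hence $G$ lifts to $\hat A$, and we regard $G$ as a closed subgroup of the glued group $A^*$.

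Apply Lemma 3.2 with $\delta=2N$, the sets
$$Z_\sigma^+=\{Y\cup Y_1:Y_1\subseteq\Omega_\sigma\},\qquad Z_\sigma^-=\{Y_0\cup Y_1:Y_1\subseteq\Omega_{\sigma_0}\},$$
and the bijections $Y\cup Y_1\mapsto Y_0\cup\beta(Y_1)$. We obtain a countable connected $A^*$-complex $Z_0^*$. Since $t_\sigma\Delta_\sigma=\Delta_{\sigma_0}$, it has finitely many orbits of simplices.

The group $K_{Y\cup Y_1}$ is the preimage in $K_Y$ of the pointwise stabilizer of $Y_1$ in $Q_\sigma$. So $t_\sigma$ conjugates $\hat K_{Y\cup Y_1}$ onto $\hat K_{Y_0\cup\beta(Y_1)}$. Thus $(g,Y)\mapsto g\hat K_Yg^{-1}$ respects the relations (1). It assigns to each vertex of $Z_0^*$, equivariantly, a compact open subgroup fixing that vertex.

**Step 4: simple connectivity.** Let $\tilde Z$ be the universal covering space of $Z_0^*$. Let $P\le A^*\times\operatorname{Aut}(\tilde Z)$ consist of the pairs $(a,\tilde a)$ in which $\tilde a$ lifts the action of $a$. Here $\operatorname{Aut}(\tilde Z)$ has the topology of pointwise convergence.

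By unique path lifting, each vertex stabilizer in $P$ maps by a topological isomorphism onto the stabilizer of the image vertex. So $P$ is a σ-compact t.d.l.c. group, and the compact open subgroups of Step 3 lift to an equivariant family $K_z$. There are finitely many orbits of simplices.

By Step 2, $c$ lifts to a map $\tilde c\colon\Phi\to\tilde Z$. Each $g\in G$ has a unique lift $\tilde g$ with $\tilde g\tilde c=\tilde cg$. The homomorphism $g\mapsto(g,\tilde g)$ is continuous on the stabilizer of a frame, hence continuous. It embeds $G$ in $P$.

Finally, let $Z$ be the barycentric subdivision of $\tilde Z$. Assign to the barycentre of a simplex the intersection of the groups $K_z$ at its vertices, and orient edges from smaller simplices to larger ones. This action is tame. Property (a) follows from (3) and Lemma 3.2, because passing to a covering space or a subdivision does not decrease distances. Property (b) holds because $Z_0$ embeds in $Z_0^*$. ∎

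## 6. From a tame action to a compact presentation

**Proposition 6.1.** *Let $P$ act tamely on $Z$. Then $P$ embeds in a compactly presented t.d.l.c. group $H$. Moreover, $H$ acts with open vertex stabilizers on a connected complex $Z''\supseteq Z$, extending the action of $P$, and $d_Z\le2d_{Z''}$ on $Z$.*

*Proof.* We use Brown's presentation for a group acting on a simply connected complex [Br, Theorem 1]. There are finite sets $\mathcal V$ and $\mathcal E$ of representatives for the orbits of vertices and edges. Each $e\in\mathcal E$ has the form $o(e)\to g_ew(e)$, with $o(e),w(e)\in\mathcal V$ and $g_e\in P$. As an abstract group, $P$ is the quotient of the free product of the groups $P_v$ ($v\in\mathcal V$) and a free group on letters $x_e$, which map to $g_e$, by the following relations:

- for each $e$ and each $h\in P_e\le P_{o(e)}$, the element $x_e^{-1}hx_e$ equals the element $g_e^{-1}hg_e$ of $P_{w(e)}$;
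- finitely many further relations, coming from a maximal tree and the orbits of 2-simplices.

We first place the stabilizers inside compactly generated groups, and then make these groups liftable.

**Step 1: compact generation.** Let $J$ be the finite set consisting of the edges in $\mathcal E$, written as pairs $(z,z')$, and the pairs $(v,v)$ with $v\in\mathcal V$. Let $F_2$ be free of rank two, and let $F_\infty\le F_2$ have infinite rank.

Fix $e=(z,z')\in J$. Let $C_e$ be the normal core of $K_{z'}$ in $K_z$. The group $P_e=P_z\cap P_{z'}$ acts by conjugation on the finite group $K_z/C_e$. The kernel $P_e^0$ of this action has finite index in $P_e$ and contains $C_e$. Since $P$ is σ-compact, there is a homomorphism $\varphi\colon F_\infty\to P_e^0$ with $C_e\varphi(F_\infty)=P_e^0$.

In $A=P\times F_2$ put
$$E_e^+=K_z\times F_\infty,\qquad E_e^-=\{(k\varphi(b),b):k\in K_z,\ b\in F_\infty\}.$$
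These cover $(K_z/C_e)\times F_\infty$, by sending $(k,b)$ and $(k\varphi(b),b)$ respectively to $(kC_e,b)$. The second map is a homomorphism because $\varphi(b)$ centralizes $K_z/C_e$.

Let $P'$ be the glued group. Both $E_e^\pm$ meet the normal subgroup $P\times1$ in $K_z\times1$, and the two covers agree there. So Lemma 3.1(b) applies with $\mathcal F=\{P\times1\}$ and $f=\mathrm{id}$. We regard $P$ as a closed subgroup of $P'$.

Let $A$ act on $Z$ through $P$. The set $\{z\}\cup K_zz'$ has diameter at most $2$ and is fixed pointwise by $P_e^0$. Apply Lemma 3.2 with this set as $Z_e^\pm$ and $\beta_e=\mathrm{id}$. We obtain a $P'$-complex $Z'\supseteq Z$ with $d_Z\le2d_{Z'}$, in which $t_e$ fixes $z$ and $z'$.

Write $K'_z=p^{-1}(K_z\times1)$. Let $N_e\le P'$ be generated by
$$p^{-1}(C_e\times F_2),\qquad t_e,\qquad\text{and finitely many coset representatives for }P_e/P_e^0 .$$
This group is open and compactly generated. Its generators fix $z$ and $z'$, and normalize $K'_z$ and $K'_{z'}$. If $\hat b$ lifts $(1,b)$ with $b\in F_\infty$, then $t_e\hat bt_e^{-1}\hat b^{-1}$ lifts an element of $C_e\varphi(b)\times1$. Hence $N_e\supseteq p^{-1}(P_e\times1)\supseteq P_e$.

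For $v\in\mathcal V$, let $N_v$ be generated by $N_{(v,v)}$, the groups $N_e$ with $o(e)=v$, and the groups $g_e^{-1}N_eg_e$ with $w(e)=v$. Then $N_v$ is open and compactly generated, fixes $v$, and has $K'_v$ as a compact open normal subgroup. Also
$$P_v\le N_v,\qquad P_e\le N_e\le N_{o(e)},\qquad g_e^{-1}N_eg_e\le N_{w(e)}.\tag{4}$$

**Step 2: the rope trick.** Write $N_v/K'_v=F_v/R_v$ with $F_v$ finitely generated and free. Let $L_v=F_v*_{R_v}F_v$. Let $\psi_v\colon L_v\to F_v/R_v$ be the quotient map on the first factor and trivial on the second.

Apply Proposition 4.3 to each $v$ and take a direct product. We obtain a compactly presented t.d.l.c. group $D$, a compact open subgroup $C$, and open subgroups $O_v$ containing $C$ as a normal subgroup, with $O_v/C=L_v$.

Now take $A=P'\times D$ and
$$E_v^+=K'_v\times O_v,\qquad E_v^-=\{(n,o)\in N_v\times O_v: nK'_v=\psi_v(oC)\}.$$
Both cover $L_v$ by $(n,o)\mapsto oC$, with kernel $K'_v\times C$. Let $P''$ be the glued group, and let $p$ now denote the new cover.

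Both $E_v^\pm$ meet $P'\times1$ in $K'_v\times1$, so Lemma 3.1(b) embeds $P'$ in $P''$ as before. Let $A$ act on $Z'$ through $P'$. Lemma 3.2 with $Z_v^\pm=\{v\}$ gives a $P''$-complex $Z''$ that contains $Z'$ isometrically.

*Claim: each $N_v$ is liftable in $P''$.*

Fix $v$ and drop it from the notation. Put
$$W=p^{-1}(K'\times C),\qquad N^\sharp=p^{-1}(N\times C),\qquad D^\sharp=p^{-1}(K'\times D).$$
Then $N\le N^\sharp$ and $N^\sharp/W=F/R$. The group $D^\sharp$ covers $D$, so it is compactly presented and hence liftable.

Fix a basis $(x_i)$ of $F$. Choose $n_i\in N^\sharp$ representing $x_iR$. Choose $a_i,b_i\in\hat E^+\le D^\sharp$ representing $x_i$ in the first and second factors of $L$. These elements and the stable letter $t$ normalize $W$. Modulo $W$ we have
$$ta_it^{-1}\equiv n_ia_i,\qquad tb_it^{-1}\equiv b_i,\qquad n_ia_k\equiv a_kn_i,\tag{5}$$
$$r(a)\equiv r(b)\quad\text{for all } r\in R.\tag{6}$$

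By Lemma 2.1(a), for large $\Sigma$ the elements $[n_i],[a_i],[b_i],[t]$ of $P''_\Sigma$ normalize the subgroup $[W]$ and satisfy (5) modulo $[W]$. By Lemma 2.1(b), we may also assume that the lift of $D^\sharp$ agrees with $s\mapsto[s]$ on $W$ and on all $a_i,b_i$. Hence *all* the relations (6) hold modulo $[W]$ in this single group $P''_\Sigma$.

Conjugating (6) by $[t]$ and using (5) gives $r([n])\,r([a])\equiv r([b])$. Comparing with (6), we obtain
$$r([n])\in[W]\quad\text{for all }r\in R .$$
Therefore $\pi$ maps the open subgroup generated by $[W]$ and the $[n_i]$ bijectively onto $N^\sharp$. The inverse is a lift of $N^\sharp$. This proves the claim.

**Step 3: lifting $P$.** Choose $\Sigma$ so that all the lifts $\lambda_v\colon N_v\to P''_\Sigma$ exist. By Lemma 2.1, after enlarging $\Sigma$ the identity
$$[g_e]^{-1}\lambda_{o(e)}(h)[g_e]=\lambda_{w(e)}(g_e^{-1}hg_e)$$
holds for $h$ in a compact generating set of $N_e$, for each $e\in\mathcal E$. By (4), both sides are homomorphisms on $N_e$. So the identity holds on $N_e$, and in particular on $P_e$.

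Send $P_v$ to $P''_\Sigma$ by $\lambda_v$, and send $x_e$ to $[g_e]$. This respects the first family of Brown's relations. The remaining relations involve finitely many elements, so they hold after one more enlargement of $\Sigma$.

We obtain a homomorphism $\lambda\colon P\to P''_\Sigma$ with $\pi\lambda=\mathrm{id}_P$. It is continuous on the open subgroups $P_v$, so it is an embedding. Take $H=P''_\Sigma$, acting on $Z''$ through $\pi$. ∎

**Proof of Theorem A.** The implication (1)⇒(2) is trivial, and (2)⇒(3) follows from (P3). Propositions 5.1 and 6.1 give (3)⇒(1).

If $G$ is compactly generated, take $X$ to be a Cayley–Abels graph. A compact generating set of $H$ moves $z_0$ a bounded distance in $Z''$, since its stabilizer is open. So for some constant $\kappa$,
$$d_X(x_0,gx_0)\le2\delta\,d_{Z''}(z_0,gz_0)\le\kappa\,|g|_H\qquad(g\in G).$$
Hence $G$ is undistorted in $H$. ∎

## 7. Simple overgroups and consequences

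We use Smith's groups $\mathcal U(M,N)$ [Sm]. Their finiteness properties were studied by Bonn and Giersbach [BG], and we include the short argument that we need.

**Lemma 7.1.** *Let $M\le\operatorname{Sym}(\Omega)$ be nontrivial, closed and compactly presented, with finitely many orbits. Suppose that its point stabilizers are compact and generate $M$. Then $M$ has an undistorted embedding in a compactly presented, abstractly simple t.d.l.c. group.*

*Proof.* Let $U=\mathcal U(M,\operatorname{Sym}(3))$. This is the group of type-preserving automorphisms of the legally coloured $(|\Omega|,3)$-biregular tree whose local actions lie in $M$ and $\operatorname{Sym}(3)$ respectively. Both groups are closed and generated by compact point stabilizers, and $\operatorname{Sym}(3)$ is transitive. By [Sm, Theorem 1], $U$ is therefore closed, locally compact and simple, and its vertex stabilizers induce the full groups $M$ and $\operatorname{Sym}(3)$. Its vertex orbits correspond to the orbits of these two groups [Sm, §3], so the quotient graph is finite.

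Stabilizers of vertices of the second type are closed with finite orbits, hence compact. So edge stabilizers are compact and open.

For a vertex $v$ of the first type, the local action $U_v\to M$ has compact kernel. It has a continuous section: send $\mu$ to the unique automorphism that fixes $v$, changes every $\Omega$-colour by $\mu$, and preserves the other colours [Sm, §3]. Thus $U_v$ covers $M$ and contains it as a closed cocompact subgroup.

By Bass–Serre theory, (P1) and (P2), $U$ is compactly presented. Since the edge groups are compact, the vertex groups are undistorted, by the path replacement argument of Lemma 3.2. ∎

**Proof of Theorem B.** A nontrivial compactly generated simple t.d.l.c. group acts faithfully on any Cayley–Abels graph with more than one vertex. So it embeds in the automorphism group of that graph. This proves necessity.

Conversely, let $G$ be closed in $\operatorname{Aut}(X)$. We may assume $G\ne1$. Take $G\le P\le H$ from Propositions 5.1 and 6.1. If $G$ is compactly generated, we first choose $X$ to be a Cayley–Abels graph on which $G$ acts faithfully if one exists. In general, to obtain both faithfulness and undistortedness, we argue as follows.

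Choose a compact open subgroup $W\le H$ fixing representatives of the finitely many $P$-orbits of vertices of $Z$. The normal core of $W$ fixes $Z$ pointwise, so Proposition 5.1(b) gives
$$G\cap\bigcap_{h\in H}hWh^{-1}=1.\tag{7}$$
If $G$ is compactly generated, take also an undistorted embedding $G\le H_1$ from Theorem A. Replace $H$ by $H\times H_1$, with $G$ embedded diagonally, and multiply $W$ by a compact open subgroup of $H_1$. Then (7) still holds, and $G$ is undistorted in $H$.

It remains to pass to a group generated by compact open subgroups. The group $\bar H=H/W[H,H]$ is finitely generated and abelian. Let $(\chi_1,\dots,\chi_r)\colon H\to\mathbb Z^r$ be the map onto $\bar H$ modulo torsion, and choose $s_i\in H$ mapping to the standard basis. Choose $m\ge2$ annihilating the torsion of $\bar H$, and put $n=m+r$. Define
$$\eta\colon H\to B=H^n\rtimes\operatorname{Sym}(n),\qquad \eta(h)=(\underbrace{h,\dots,h}_{m},\,s_1^{-m\chi_1(h)},\dots,s_r^{-m\chi_r(h)}).$$
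This is an undistorted embedding, and the coordinates of $\eta(h)$ sum to zero in $\bar H$.

Let $W_1=W^n\rtimes\operatorname{Sym}(n)$. Modulo the normal closure of $W_1$, the $n$ commuting copies of $H$ are identified and $W$ is killed. So the quotient map, restricted to $H^n$, factors through the sum map $H^n\to\bar H$. Hence $\eta(H)$ lies in that normal closure. Being compactly generated, it lies in a subgroup $B_0$ generated by finitely many conjugates $W_1,\dots,W_k$ of $W_1$.

For $\Sigma=(W_1\cup\dots\cup W_k)^l$ with $l$ large, Lemma 2.1(c) lifts $\eta$ to an embedding $\eta'\colon H\to M_1=(B_0)_\Sigma$. It is undistorted because $\pi\eta'=\eta$. The compactly presented group $M_1$ is generated by the compact open subgroups $[W_i]$.

Let $M$ be the image of $M_1$ in the symmetric group of $\Omega=\bigsqcup_iM_1/[W_i]$. The map $M_1\to M$ is a cover. If $g\in G$ and $\eta'(g)$ lies in its kernel, then $\eta(hgh^{-1})\in W_1$ for all $h\in H$, so $g=1$ by (7). Thus $G$ embeds in $M$, and is undistorted there if it is compactly generated. Now apply Lemma 7.1. ∎

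**Proof of Corollary C.** Every countable group embeds in a finitely generated group, which acts freely on its Cayley graph. So Theorem B gives (1).

Tucker-Drob [TD, Corollary 1.3] proved that for every countable family of second countable locally compact groups, some finitely generated group coarsely embeds in none of them. By Theorem B, some compactly presented simple t.d.l.c. group then coarsely embeds in none of them. This gives (3), since only countably many groups are computable relative to a given oracle. Compactly generated simple t.d.l.c. groups are second countable, so it also shows that the compactly presented ones lie in uncountably many quasi-isometry classes.

For the exact count, consider the standard Borel space of connected locally finite graphs with vertex set $\mathbb N$. Large-scale simple connectivity is a Borel condition. So is vertex-transitivity, by König's lemma. Two vertex-transitive graphs are quasi-isometric exactly when, for some $k$, there is a $(k,k)$-quasi-isometry between them sending $0$ to $0$. By König's lemma again, this is a Borel equivalence relation.

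On the large-scale simply connected vertex-transitive graphs it has uncountably many classes, by (P3) and the previous paragraph. By Silver's theorem [Si], a Borel equivalence relation with uncountably many classes has $2^{\aleph_0}$ classes. Each such graph is a Cayley–Abels graph of its automorphism group, which completes (2). ∎

## 8. Total disconnectedness is necessary

**Proof of Theorem D.** By P. Hall [Ha], there is a finitely generated group $\Gamma$ with a central subgroup isomorphic to $\mathbb Q$. Let
$$G=(\Gamma\times\mathbb R)/\{(q,-q):q\in\mathbb Q\}.$$
This is a compactly generated Lie group with identity component $\mathbb R$.

Suppose that $G$ embeds in a compactly presented locally compact group $H$. By the Gleason–Yamabe theorem, $H^\circ$ has a largest compact normal subgroup, and the quotient of $H^\circ$ by it is a Lie group. Divide $H$ by this subgroup. We obtain a homomorphism $f\colon G\to H$, where $H$ is compactly presented and $L=H^\circ$ is a Lie group with no nontrivial compact normal subgroup. On $\mathbb R$ we have $f(t)=\exp(t\zeta)$ with $\zeta\ne0$.

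By Gleason–Yamabe again, some open subgroup $H_1\le H$ has a compact normal subgroup $U$ such that $H_1/U$ is a connected Lie group. Then $U\cap L=1$, and $H_1/LU$ is both connected and totally disconnected. So $H_1=L\times U$ with $U$ profinite. Since $L$ has no small subgroups, $U\cap hUh^{-1}$ is open in $hUh^{-1}$ for every $h\in H$. Thus $H$ commensurates $U$.

Choose a finite set $S$ that contains generators of $f(\Gamma)$ and, together with $U$, generates $H$ modulo $L$. Give $H_0=\langle S,U\rangle$ the group topology in which $U$ is compact and open. The map $H_0\to H/L$ is an open surjection with discrete kernel $\Lambda=H_0\cap L$, and $\Lambda\supseteq\exp(\mathbb Q\zeta)$.

The group $H_0$ is compactly generated. The group $H/L$ is compactly presented, because $L$ is compactly generated. So $\Lambda$ is normally generated in $H_0$ by a compact, hence finite, set [CH, §8.A]. As $U$ centralizes $L$, the group $\Lambda$ is generated by the $\langle S\rangle$-conjugates of finitely many elements.

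Let $\tilde L$ be the universal covering group of $L$. Connected Lie groups have finitely generated fundamental groups. So the preimage of $\Lambda$ in $\tilde L$ lies in a finitely generated subgroup of $B=\tilde L\rtimes\operatorname{Aut}(\tilde L)$. The Lie group $B$ has finitely many components, since $\operatorname{Aut}(\tilde L)$ is real algebraic. Intersect our subgroup with $B^\circ$ and take its preimage in the universal covering group $B'$ of $B^\circ$. This gives a finitely generated subgroup $\Pi\le B'$ containing $\exp(\mathbb Q\zeta)$.

By Ado's theorem, $B'$ has a finite-dimensional representation $\rho$ with injective differential. By Mal'cev's theorem, the finitely generated linear group $\rho(\Pi)$ is residually finite, so its divisible subgroup $\rho(\exp\mathbb Q\zeta)$ is trivial. Hence $d\rho(\zeta)=0$, contradicting $\zeta\neq0$. ∎

## References

- [BM] L. Bartholdi, R. Mikhailov, *Every countable group embeds in a group of type $FP_n$*, arXiv:2609.37562.
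- [BG] L. Bonn, S. Giersbach, *Simple totally disconnected locally compact groups separated by finiteness properties*, arXiv:2509.05101.
- [Br] K. S. Brown, *Presentations for groups acting on simply-connected complexes*, J. Pure Appl. Algebra 32 (1984).
- [BuM] M. Burger, S. Mozes, *Groups acting on trees: from local to global structure*, Publ. Math. IHÉS 92 (2000).
- [CC] P.-E. Caprace, Y. Cornulier, *On embeddings into compactly generated groups*, Pacific J. Math. 269 (2014); arXiv:1211.5509.
- [CH] Y. Cornulier, P. de la Harpe, *Metric Geometry of Locally Compact Groups*, EMS, 2016.
- [Gi] S. Giersbach, *Quasi-isometries between graphs of totally disconnected locally compact groups*, arXiv:2608.30881.
- [Ha] P. Hall, *Finiteness conditions for soluble groups*, Proc. London Math. Soc. 4 (1954).
- [Hi] G. Higman, *Subgroups of finitely presented groups*, Proc. Roy. Soc. London A 262 (1961).
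- [Le] I. J. Leary, *Subgroups of almost finitely presented groups*, Math. Ann. 372 (2018).
- [LLMW] F. Lehner, C. Lindorfer, R. G. Möller, W. Woess, *Graphs of group actions and group actions on trees*, arXiv:2603.29030.
- [LS] R. Lyndon, P. Schupp, *Combinatorial Group Theory*, Springer, 1977.
- [MN] A. Melnikov, A. Nies, *Computably totally disconnected locally compact groups*, arXiv:2204.09878.
- [OA] OpenAI, *Finite algebraic envelopes and the Boone–Higman conjecture* and *A universal group of type $F_\infty$*, preprints, 2026.
- [Ol] A. Yu. Olshanskii, *On subgroup distortion in finitely presented groups*, Sb. Math. 188 (1997).
- [ST] M. de la Salle, R. Tessera, *Characterizing a vertex-transitive graph by a large ball*, J. Topol. 12 (2019); arXiv:1508.02247.
- [Si] J. H. Silver, *Counting the number of equivalence classes of Borel and coanalytic equivalence relations*, Ann. Math. Logic 18 (1980).
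- [Sm] S. M. Smith, *A product for permutation groups and topological groups*, Duke Math. J. 166 (2017); arXiv:1407.5697.
- [TD] R. Tucker-Drob, *Obstructions to coarse universality for finitely generated groups*, arXiv:2607.00963.
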